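\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{qu}[thm]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}

\newcommand{\vb}{\mathrm{vb}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\bt}{b_1^{(2)}}
\newcommand{\HH}{\mathcal H}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Virtual homology of special groups and profinite recognition of direct products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in positive characteristic, the virtual second Betti number of a torsion-free, virtually compact special group is infinite unless the group is free, a surface group or virtually abelian. This settles Mel'nikov's surface group conjecture, and shows that free and surface groups are profinitely rigid among virtually compact special groups. We then prove that a finitely presented, residually finite group splits as a direct product whenever it has the profinite completion of a product of finitely presented, residually finite groups with positive first $L^2$-Betti number. In particular, Bridson's conjecture on products of free groups reduces to Remeslennikov's question.
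\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about recognising free groups, surface groups and their direct products from finite-index subgroups. For a group $G$ and a field $k$ we write $b_n^k(G)=\dim_kH_n(G;k)$, and we define the \emph{virtual $n$-th Betti number} by
\[
\vb_n^k(G)=\sup\{b_n^k(H)\mid H\le G\text{ has finite index}\}.
\]
A \emph{surface group} is the fundamental group of a closed aspherical surface. A group is \emph{special} if it embeds in a finitely generated right-angled Artin group (RAAG). It is \emph{compact special} if it is the fundamental group of a compact cube complex with a local isometry to a Salvetti complex.

\subsection{Virtual homology of special groups}

Fruchter and Morales \cite[Theorem A]{FM} showed that $\vb_2^k$ is finite only for free, free abelian and surface groups within two classes: finitely generated residually free groups, and hyperbolic graphs of free groups with cyclic edge groups. In the hyperbolic case their homology comes from the surface subgroups found by Wilton \cite{Wi18}. Later work on virtual torsion \cite{AF} and on profinite free products \cite{JSZ} also assumes that the edge groups are (virtually) cyclic.

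We extend the classification to all virtually compact special groups. By Agol's theorem \cite{Agol}, these include all cubulated hyperbolic groups, a class in which surface subgroups are not known to exist in general.

\begin{mainthm}\label{A}
Let $G$ be a torsion-free, virtually compact special group, and let $k$ be a field of positive characteristic. Then
\begin{enumerate}
\item $\vb_2^k(G)=0$ if and only if $G$ is free;
\item $\vb_2^k(G)=1$ if and only if $G$ is a surface group;
\item $1<\vb_2^k(G)<\infty$ if and only if $G$ is virtually $\Z^d$ with $d\ge3$;
\item $\vb_2^k(G)=\infty$ in all other cases.
\end{enumerate}
The same holds in characteristic zero if $G$ is not hyperbolic, or if $G$ has a quasiconvex surface subgroup.
\end{mainthm}

We do not settle the remaining hyperbolic groups in characteristic zero; see Section~\ref{questions}. When abelian subgroups are available, neither compactness nor the characteristic matters.

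\begin{mainthm}\label{B}
Let $G$ be a virtually special group that is not virtually abelian. If $G$ contains $\Z^n$, where $n\ge1$, then $\vb_n^k(G)=\infty$ for every field $k$.
\end{mainthm}

These two theorems contain \cite[Theorem A]{FM}. Indeed, finitely generated residually free groups are virtually special, and the hyperbolic groups considered there are virtually compact special \cite{HsW,Wise} and are either free or have quasiconvex surface subgroups \cite{Wi18}. Moreover, a limit group of cohomological dimension at least $n\ge3$ contains $\Z^n$.

The core of Theorem~\ref{A} is part (1). It does not follow from cohomological goodness, since the non-zero module $H^2(G;\F_pG)$ could a priori have no non-zero finite quotient. The finite quotients of this module were studied by Jaikin-Zapirain and Morales \cite{JM}. We construct one when $G$ is a graph of free groups with a malnormal edge group of any rank, using a small cancellation argument for modules. To pass from one homology class to many, we use a theorem of Wilton \cite{Wi24} and the free product argument of \cite{FM}.

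\subsection{The surface group conjecture}

Mel'nikov's conjecture (Problem 7.36 of the Kourovka Notebook) was known for residually free groups \cite{FM}, for two-generator groups \cite{GKL}, and when some finite-index subgroup has non-zero second integral cohomology \cite{JM}. Combining Theorem~\ref{A} with \cite{GKL,JM,Lin} proves it in general.

\begin{maincor}\label{C}
Let $G$ be an infinite, finitely generated, residually finite group all of whose finite-index subgroups are one-relator groups. Then $G$ is free, a surface group or a Baumslag--Solitar group $\mathrm{BS}(1,n)$.
\end{maincor}

\subsection{Profinite rigidity within the class of special groups}

Remeslennikov asked whether finitely generated free groups are determined by their profinite completions. This is known among limit groups and among residually finite graphs of free groups with cyclic edge groups \cite{Wi18,Mor}. Surface groups are known to be determined among groups with cohomological dimension two and $b_2^{(2)}=0$, a result whose analogue for free groups was left open \cite{JM}.

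\begin{maincor}\label{D}
Let $S$ be a finitely generated free group or a surface group, and let $\wh G\cong\wh S$. Then $G\cong S$ provided that either $G$ is virtually compact special, or $S$ is free and $G$ is a residually finite one-relator group.
\end{maincor}

\subsection{Profinite rigidity and direct products}

Bridson conjectured that direct products of free groups are profinitely rigid among finitely presented, residually finite groups (see \cite[Section 1.4]{FM}). Fruchter and Morales proved this among finitely presented residually \emph{free} groups, relying on the structure theory of \cite{BHMS}. Bridson, Reid and Spitler \cite{BRS} proved the analogous statement for the squares of certain Seifert fibred groups, by arithmetic methods. We show that the product decomposition itself can be recovered without residual freeness, and for far more general factors.

\begin{mainthm}\label{E}
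Let $\Gamma_1,\dots,\Gamma_n$ be finitely presented, residually finite groups with $\bt(\Gamma_i)>0$, let $d\ge0$, and put $\Gamma=\Gamma_1\times\dots\times\Gamma_n\times\Z^d$. If $G$ is finitely presented and residually finite, and $\wh G\cong\wh\Gamma$, then
\[
G\cong G_1\times\dots\times G_n\times\Z^d\qquad\text{with }\wh{G_i}\cong\wh{\Gamma_i}\text{ for all }i.
\]
\end{mainthm}

The examples of Platonov and Tavgen \cite{PT} show that finite generation of $G$ would not suffice.

\begin{maincor}\label{F}
In the setting of Theorem~\ref{E}, we have $G\cong\Gamma$ in each of the following cases:
\begin{enumerate}
\item every $\Gamma_i$ is profinitely rigid among finitely presented, residually finite groups;
\item every $\Gamma_i$ is a free or a surface group, and $G$ is virtually compact special.
\end{enumerate}
\end{maincor}

By (1), a positive answer to Remeslennikov's question implies Bridson's conjecture. Part (1) also applies unconditionally to arbitrary finite products of the profinitely rigid triangle groups of \cite{BMRS}.

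\section{Preliminaries}

\subsection{Special groups}

A subgroup $H\le G$ is a \emph{virtual retract} if it is a retract of a finite-index subgroup of $G$. In that case $\vb_n^k(G)\ge b_n^k(H)$. Moreover, every finite-index subgroup of $H$ then contains $H\cap G_0$ for some finite-index normal subgroup $G_0$ of $G$.

\begin{thm}\label{hyp}
Let $G$ be a hyperbolic compact special group.
\begin{enumerate}
\item Quasiconvex subgroups of $G$ are compact special and are virtual retracts \cite{Hag,HW}.
\item Some finite-index subgroup of $G$ has a malnormal quasiconvex hierarchy. That is, it can be reduced to trivial groups by finitely many successive one-edge splittings, each over a subgroup that is malnormal and quasiconvex in the group being split \cite{Wise,AGM}.
\item If $G$ is neither free nor a surface group, then it has a one-ended quasiconvex subgroup of infinite index \cite[Theorem A]{Wi24}.
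\item If $G$ is non-elementary and $Q\le G$ is quasiconvex of infinite index, then $G$ has a quasiconvex subgroup isomorphic to $Q*\Z$ \cite[Theorem 1]{Arz}.
\end{enumerate}
\end{thm}

A virtually compact special group is either hyperbolic or contains $\Z^2$ \cite[Corollary 4]{CH}. It is also \emph{good} \cite{Sch}: the group and its profinite completion have the same cohomology with finite coefficients.

Let $A(\Delta)$ be the RAAG on a finite graph $\Delta$. The conjugates of the subgroups $A(S)$, for $S$ a set of vertices, are called \emph{parabolic}. We write $S^\perp$ for the set of vertices outside $S$ that are adjacent to all of $S$.

\begin{prop}\label{raag}
The following hold in $A(\Delta)$.
\begin{enumerate}
\item Roots are unique. Every subgroup lies in a least parabolic subgroup, its \emph{parabolic closure}, which is also the parabolic closure of one of its finite subsets. The normaliser of $A(S)$ is $A(S)\times A(S^\perp)$ \cite{AM}.
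\item The centraliser of any subset has the form $\Z^m\times P$, with $P$ parabolic and centreless \cite{DKR}.
\item Finitely generated abelian subgroups are virtual retracts \cite{Min}.
\end{enumerate}
\end{prop}

A compact special group acts cocompactly on a convex subcomplex of the universal cover of a Salvetti complex. So does every parabolic subgroup, and this property passes to finite intersections. Hence the intersection of the former with a parabolic subgroup is compact special.

\subsection{$L^2$-Betti numbers}

We write $b_1=b_1^{\Q}$, and refer to \cite{Luck} for von Neumann dimension.

\begin{thm}\label{l2}
Let $G$ be finitely generated, and let $(G^{(m)})$ be a descending chain of finite-index normal subgroups with intersection $K$. Put $x_m=b_1(G^{(m)})/[G:G^{(m)}]$.
\begin{enumerate}
\item If $G$ is finitely presented, then $(x_m)$ converges to the first $L^2$-Betti number of the $G/K$-cover of a finite presentation complex. Thus the limit depends only on $K$, and equals $\bt(G)$ if $K=1$ \cite[Theorem 13.3]{Luck}.
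\item If $K=1$, then $\bt(G)\ge\limsup x_m$ \cite[Theorem 1.1]{LO}.
\item If $\bt(G)>0$, then every infinite normal subgroup of $G$ is non-amenable \cite[Theorem 7.2]{Luck}, and has finite index if it is finitely generated \cite{Gab}.
\end{enumerate}
\end{thm}

\section{Classifying special groups by their virtual homology}

In the first two subsections $k=\F_p$, and all modules are left modules.

\subsection{Modules over free groups}

Let $A$ be a finitely generated free group with Cayley tree $\mathcal T$. Part (2) of the next lemma is known (compare \cite{RR,GJ}), and its proof is a linear form of Marshall Hall's argument.

\begin{lem}\label{tree}
Let $M$ be a finitely presented $kA$-module. Every finite subset of $M$ lies in a finite subspace $W$ that generates $M$ and has the following properties, where $M(Y)=\sum_{g\in Y}gW$ for a subtree $Y\subseteq\mathcal T$.
\begin{enumerate}
\item $M(Y)\cap M(Y')=M(Y\cap Y')$ whenever $Y\cap Y'\neq\emptyset$.
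\item $W$ injects into a finite quotient module of $M$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a finite presentation whose generators $x_i$ include the given set. Choose $r$ so that the relators involve only group elements of length at most $r$, and let $W$ be the span of $\{gx_i: |g|\le r\}$. For each basis element $s$ of $A$ put $W_s=W\cap s^{-1}W$, and let
\[
\wt M=(kA\otimes_kW)\big/\langle s\otimes w-1\otimes sw\mid s,\ w\in W_s\rangle .
\]
By induction on $|g|$, we have $g\otimes x_i=1\otimes gx_i$ in $\wt M$ for $|g|\le r$. So the elements $1\otimes x_i$ generate $\wt M$ and satisfy the relators. Hence the multiplication map $\wt M\to M$ is an isomorphism.

This exhibits $M$ as the colimit of a tree of vector spaces over $\mathcal T$, with vertex spaces $g\otimes W$ and injective edge maps. Attaching one vertex at a time, we see that the colimit over a subtree $Y$ embeds in $M$, with image $M(Y)$. Therefore $M(Y\cup Y')$ is the pushout of $M(Y)$ and $M(Y')$ over $M(Y\cap Y')$, which gives (1).

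For (2), extend each injection $s\colon W_s\to W$ to an automorphism of $W$. This makes $W$ a $kA$-module. The action map $kA\otimes W\to W$ descends to $M$, and is the identity on $W$.
\end{proof}

A family $C_1,\dots,C_m\le A$ is \emph{malnormal} if $gC_ig^{-1}\cap C_j\ne1$ implies that $i=j$ and $g\in C_i$. The following lemma is modelled on group-theoretic Dehn filling, and on Wise's malnormal special quotient theorem \cite{Wise} in particular.

\begin{lem}\label{fill}
Let $C_1,\dots,C_m$ be a malnormal family of finitely generated subgroups of $A$. Let $M$ be a finitely presented $kA$-module, and let $N_i\le M$ be finitely generated $kC_i$-submodules. Then there are finite subspaces $S_i\le N_i$ with the following property. If $L_i\le N_i$ are $kC_i$-submodules of finite codimension with $L_i\cap S_i=0$, then there is a homomorphism $f$ from $M$ to a finite $kA$-module with $N_i\cap\ker f=L_i$ for all $i$.
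\end{lem}

\begin{proof}
Choose $W$ as in Lemma~\ref{tree}, containing generators of each $N_i$. Let $Y_i\subseteq\mathcal T$ be the subtree spanned by $C_i$, so that $N_i\subseteq M(Y_i)$. For a pair $\alpha=(j,gC_j)$, put $Y_\alpha=gY_j$ and $L_\alpha=gL_j$.

Each $C_i$ acts cocompactly on $Y_i$, so there is an $R$ such that $Y_i$ lies within distance $R$ of $C_i$. By malnormality and the pigeonhole principle, we may also assume that $Y_\alpha\cap Y_\beta$ has diameter at most $R$ whenever $\alpha\ne\beta$. Let $\mathcal B$ be the ball of radius $2R$ about $1$, and set $S_i=N_i\cap M(\mathcal B)$.

We claim that $N_i\cap\sum_\alpha L_\alpha=L_i$. Write $\alpha_0=(i,C_i)$, and let $n=\sum l_\alpha\in N_i$ be a finite sum with $l_\alpha\in L_\alpha$. Suppose that $l_\alpha\neq0$ for some $\alpha\ne\alpha_0$, and among these choose $\alpha=(j,gC_j)$ with $Y_\alpha$ farthest from $1$. Denote by $x_\beta$ the vertex of $Y_\beta$ nearest to $1$, and consider the subtree
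\[
Z=[1,x_\alpha]\cup\bigcup_\beta\big([1,x_\beta]\cup Y_\beta\big),
\]
where $\beta$ runs over $\alpha_0$ and the indices $\beta\ne\alpha$ with $l_\beta\ne0$.

By the choice of $\alpha$, the segments in this union can meet $Y_\alpha$ only in $x_\alpha$. If $y\in Y_\beta\cap Y_\alpha$, then $[1,y]$ passes through $x_\beta$ and then through $x_\alpha$. Hence $x_\alpha\in Y_\beta$, and $d(x_\alpha,y)\le R$. So $Z\cap Y_\alpha$ lies in the $R$-ball about $x_\alpha$. Now
\[
l_\alpha=n-\sum_{\beta\ne\alpha}l_\beta\in M(Z)\cap M(Y_\alpha)=M(Z\cap Y_\alpha).
\]
Choosing the representative $g$ within distance $R$ of $x_\alpha$, we obtain $g^{-1}l_\alpha\in L_j\cap M(\mathcal B)=0$. This contradiction proves the claim.

Each $L_i$ is finitely generated, since it has finite codimension in $N_i$. So $M/\sum_\alpha L_\alpha$ is a finitely presented $kA$-module, and it contains the finite spaces $N_i/L_i$. Apply Lemma~\ref{tree}(2) to it.
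\end{proof}

\subsection{Graphs of free groups}

\begin{prop}\label{key}
Let $H$ split as $A*_CB$ or as $A*_C$, where the vertex groups are finitely generated free groups and virtual retracts of $H$, and $C$ is finitely generated and malnormal in $H$. If $H$ is not free, then $\vb_2^{k}(H)>0$.
\end{prop}

Realise the splitting as a graph of finite graphs. Its universal cover $X$ is a contractible, locally finite $2$-complex. It is built from trees $X_v$ and products $X_e\times[0,1]$, indexed by the vertices and edges of the Bass--Serre tree. Let $D=H^2_c(X;k)$. The $2$-cells of $X$ correspond to the edges of the trees $X_e$, so there is an exact sequence of $kH$-modules
\begin{equation}\label{mv}
\bigoplus_vH^1_c(X_v;k)\longrightarrow\bigoplus_eH^1_c(X_e;k)\longrightarrow D\longrightarrow0 .
\end{equation}
The first map pulls a class back, with signs, to the adjacent edge spaces. Let $N_e\le D$ be the image of $H^1_c(X_e;k)$. Fix an edge $e$ with stabiliser $C$, and write $N=N_e$.

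The next lemma analyses the ends of the two halfspaces of $e$. These were related to $H^2(H;\Z H)$ by Mihalik and Shepherd \cite{MS}.

\begin{lem}\label{fp}
The $kC$-module $N$ is finitely presented.
\end{lem}

\begin{proof}
The module $H^1_c(X_e;k)$ is finitely presented, and is finite if the rank $r$ of the free group $C$ is at most one. So assume that $r\ge2$. Cut $X$ along $X_e\times\{1/2\}$ into two simply connected halves $X_\pm$. By the Mayer--Vietoris sequence, the kernel of $H^1_c(X_e;k)\to D$ is $K_++K_-$, where $K_\pm$ is the image of $H^1_c(X_\pm;k)$. By symmetry, it suffices to show that $K_+$ is finitely generated.

A \emph{cut} is a set $U$ of vertices of $X_+$ with finite coboundary. It defines a class $[U]\in K_+$, namely the restriction of $\delta 1_U$. Since $X_+$ is simply connected, every compactly supported $1$-cocycle is the coboundary of a function, and the level sets of that function are cuts. So the classes $[U]$ span $K_+$.

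We apply the Dicks--Dunwoody theorem \cite[Theorem II.2.20]{DD} to the $1$-skeleton of $X_+$. It provides $C$-invariant nested families of cuts $E_1\subseteq E_2\subseteq\cdots$, whose union generates the Boolean algebra of all cuts. For each $n$ there is a $C$-tree $T_n$, and an equivariant map $\varphi$ from the vertices of $X_+$ to $T_n$, such that $\varphi^{-1}$ identifies the halfspaces of $T_n$ with the members of $E_n$ and their complements. For nested cuts, $1_U1_{U'}$ is one of $0$, $1_U$, $1_{U'}$ and $1_U+1_{U'}-1$. Hence the classes $[U]$ with $U\in\bigcup_nE_n$ already span $K_+$.

The stabiliser of an edge of $T_n$ preserves a finite, non-empty set of edges of $X_+$, and so is trivial. Fix a vertex $x_0\in X_e$. As $C$ acts cocompactly on $X_e$, the class $[U]$ depends only on the set $\{g\in C: gx_0\in U\}$, up to finite differences. Let $T\subseteq T_n$ be a minimal $C$-invariant subtree. We make two observations.
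\begin{itemize}
\item An edge $\varepsilon$ outside $T$ defines the zero class. Indeed, it separates $g\varphi(x_0)$ from $T$ only if $g^{-1}\varepsilon$ lies on the geodesic from $\varphi(x_0)$ to $T$, and this happens for finitely many $g$.
\item Two edges of $T$ that meet at a vertex $u$ of valence two in $T$ define the same class up to sign. Indeed, $u$ has trivial stabiliser, so $g\varphi(x_0)$ projects to $u$ for at most one $g$.
\end{itemize}
Erase the vertices of valence two from $T$. Suppose that the quotient graph of groups has $a$ edges, and $b$ vertices with trivial group. Those vertices have valence at least three, so $3b\le2a$. Also $r\ge a-b+1$, and therefore $a\le3r-3$.

It follows that, up to sign, the non-zero classes $[U]$ with $U\in E_n$ form at most $3r-3$ orbits. This bound does not depend on $n$, so it also holds for $\bigcup_nE_n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
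If $D=H^2(H;kH)$ vanished, then $H$ would have cohomological dimension at most one over $k$. Being torsion-free, it would be free by Dunwoody's theorem \cite{Dun}. So $D\ne0$. Since $N$ generates $D$, we also have $N\ne0$.

For a vertex $v$, let $M_v$ be the quotient of $\bigoplus_{e'\ni v}N_{e'}$ by the image of $H^1_c(X_v;k)$. By Lemma~\ref{fp}, this is a finitely presented module over the stabiliser of $v$. Each $N_{e'}$ embeds in $M_v$, because its inclusion into $D$ factors through $M_v$. A $kC$-homomorphism from $N$ to a $kH$-module $F$ induces a $kH$-homomorphism $\bigoplus_{e'}N_{e'}\to F$. By \eqref{mv}, the latter descends to $D$ as soon as its restriction to $\bigoplus_{e'\ni v}N_{e'}$ factors through $M_v$ for one vertex $v$ in each orbit. We construct a non-zero homomorphism of this kind with $F$ finite.

We use two facts about a finite group $Q$, both of which follow from the self-injectivity of $kQ$. Every finite $kQ$-module embeds in a free one of finite rank. Also, any isomorphism between submodules of a finite free module extends to an automorphism: extend it to injective hulls, and apply the Krull--Schmidt theorem to their complements.

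Suppose first that $H=A*_CB$, and write $M_A,M_B$ for the modules at the ends of $e$. Applying Lemma~\ref{fill} to each gives two finite subspaces of $N$. By Lemmas~\ref{fp} and~\ref{tree}(2), there is a proper $kC$-submodule $L<N$ of finite codimension that meets both trivially. We obtain homomorphisms $f_A\colon M_A\to V_A$ and $f_B\colon M_B\to V_B$ to finite modules, both with kernel $L$ on $N$.

As $A$ and $B$ are virtual retracts, there is a finite quotient $\bar H$ of $H$ such that their actions on $V_A$ and $V_B$ factor through their images in $\bar H$. The module $F=(k\bar H)^m$ is free over the group algebra of every subgroup of $\bar H$. So, for large $m$, we may embed both $V_A$ and $V_B$ in $F$. There is then a $kC$-automorphism $\theta$ of $F$ with $\theta f_B=f_A$ on $N$. Keep the action of $A$ on $F$, and let $b\in B$ act as $\theta b\theta^{-1}$. This is a new action of $H$, for which $f_A$ and $\theta f_B$ define a non-zero homomorphism $D\to F$.

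Suppose now that $H=A*_C$, with stable letter $t$ and $tCt^{-1}\le A$. The edges at the vertex fixed by $A$ are the $A$-translates of $e$ and $te$, and the family $\{C,tCt^{-1}\}$ is malnormal in $A$. Apply Lemma~\ref{fill} to $N,tN\le M_A$, and choose a proper $L<N$ of finite codimension that meets $S_1+t^{-1}S_2$ trivially. As before, we obtain a $kA$-homomorphism $f\colon M_A\to F=(k\bar H)^m$ with kernel $L$ on $N$ and kernel $tL$ on $tN$. There is a $kC$-automorphism $\theta$ of $F$ with $\theta f(n)=t^{-1}f(tn)$ for all $n\in N$. Letting $t$ act as $t\theta$ gives a new action of $H$, for which $f$ defines a non-zero homomorphism $D\to F$.

In both cases, let $H_0$ be the kernel of the new action. Composing with a suitable linear functional on $F$, we obtain a non-zero $H_0$-invariant functional on $D$. Such a functional is an $H_0$-invariant, locally finite $2$-cycle on $X$. It descends to a non-zero $2$-cycle on the finite aspherical $2$-complex $H_0\backslash X$, so $b_2^k(H_0)>0$.
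\end{proof}

\subsection{Abelian subgroups}

From now on $k$ is an arbitrary field.

\begin{lem}\label{vf}
Let $G\le A(\Delta)$, and let $a\in G$ be non-central in $G$. Then there is a homomorphism $\pi$ from $G$ to a finitely generated virtually free group such that $\pi(a)$ has infinite order and $\pi(G)$ is not virtually cyclic.
\end{lem}

\begin{proof}
Let $J\unlhd G$ be generated by the commutators $[x^2,y^2]$ with $x,y\in G$. After conjugating, its parabolic closure is some $A(S)$, and then $G\le A(S)\times A(S^\perp)$. The projection of $G$ to $A(S^\perp)$ kills $J$, so its image is abelian by uniqueness of roots. Hence $a$ projects non-trivially to $A(S)$, and some $v\in S$ occurs in a cyclically reduced conjugate of $a$.

View $A(\Delta)$ as the HNN extension of $B=A(\Delta\smallsetminus v)$ in which the stable letter $v$ centralises $P=A(\{v\}^\perp)$. Then $a$ is loxodromic on the Bass--Serre tree. So is some $j\in J$. Otherwise every finite subset of $J$ would fix a vertex, and $A(S)$ would lie in a conjugate of $B$, which is impossible since $v\in S$.

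The retract $P$ is separable in $B$. Choose a finite quotient $\bar B$ in which the finitely many elements of $B\smallsetminus P$ that occur in cyclically reduced HNN forms of $a$ and $j$ stay outside $\bar P$. Let $\pi$ be the induced map to the virtually free group $\langle\bar B,v\mid[v,\bar P]=1\rangle$. Both $\pi(a)$ and $\pi(j)$ are loxodromic. If $\pi(G)$ were virtually cyclic, it would preserve a line, on which squares act by translations. Then $\pi(J)$ would fix this line pointwise, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
We may assume that $G$ is a non-abelian subgroup of a RAAG. It has a subgroup $E\cong\Z^n$ containing a non-central element $a$: if the given copy of $\Z^n$ is central, adjoin a non-central element and pass to a subgroup of rank $n$.

Fix $m\ge1$, and take $\pi$ as in Lemma~\ref{vf}. There are $mn$ conjugates of $a$ whose images generate pairwise non-commensurable infinite cyclic subgroups. Let $E_i$ be the corresponding conjugates of $E$. Suitable powers of these images freely generate a free group. By Marshall Hall's theorem, this is a retract of a finite-index subgroup of the target of $\pi$. Each $E_i$ is also a virtual retract, by Proposition~\ref{raag}(3).

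Combining these retractions, we find a finite-index subgroup $G_0\le G$ and a homomorphism $\phi\colon G_0\to\Z^l$ that is injective on each $E_i\cap G_0$, such that the images $B_i=\phi(E_i\cap G_0)$ span a subspace of $\Q^l$ of dimension at least $mn$. Each $B_i$ has rank $n$. So, after relabelling, the spaces $U_0=0$ and $U_i=\Q B_1+\dots+\Q B_i$ increase strictly for $i\le m$.

Build a basis of $\Q^l$ by successively extending a basis of $U_{i-1}$ to one of $U_i$ with vectors from $\Q B_i$, and then completing it. Scale the basis so that its integral span $\Lambda$ lies in $\Z^l$ and satisfies $\Lambda\cap\Q B_i\le B_i$ for all $i\le m$. Then $\phi$ maps $E_i\cap\phi^{-1}(\Lambda)$ isomorphically onto the direct summand $\Lambda\cap\Q B_i$ of $\Lambda$. This summand lies in $U_i$ and contains a basis vector outside $U_{i-1}$. Hence its fundamental class in $H_n(\Lambda;k)=\bigwedge^n(\Lambda\otimes k)$ lies in $\bigwedge^n((\Lambda\cap U_i)\otimes k)$, but not in $\bigwedge^n((\Lambda\cap U_{i-1})\otimes k)$. These $m$ classes are therefore independent, and $b_n^k(\phi^{-1}(\Lambda))\ge m$.
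\end{proof}

\subsection{Proof of Theorem~\ref{A} and its corollaries}

\begin{proof}[Proof of Theorem~\ref{A}]
Free groups have $\vb_2^k=0$, and surface groups have $\vb_2^k=1$. If $G$ is virtually $\Z^d$, then $\vb_2^k(G)\ge\binom d2$. It is also finite, by the Lyndon--Hochschild--Serre spectral sequence, because each finite-index subgroup has a normal copy of $\Z^d$ with quotient of bounded order. A torsion-free group that is virtually free, or virtually a surface group, is itself free or a surface group. So it remains to show that $\vb_2^k(G)=\infty$ when $G$ is not free, a surface group or virtually abelian, and for this we may assume that $G$ is compact special.

If $G$ is not hyperbolic, then it contains $\Z^2$ and Theorem~\ref{B} applies. Let $G$ be hyperbolic. We first find a quasiconvex subgroup $Q$ of infinite index with $b_2^k(Q)>0$. In characteristic zero, take an orientable finite-index subgroup of the given surface subgroup.

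In characteristic $p$, we may assume that $k=\F_p$. By Theorem~\ref{hyp}(1)--(3), $G$ has a one-ended quasiconvex subgroup of infinite index with a malnormal quasiconvex hierarchy. The top of the hierarchy is not free, and the bottom consists of trivial groups. So some non-free group $H$ in the hierarchy splits with free vertex groups. The groups in the hierarchy are quasiconvex, so these vertex groups are finitely generated virtual retracts of $H$. Proposition~\ref{key} now provides $Q$, as a finite-index subgroup of $H$.

We conclude as in \cite{FM}. By Theorem~\ref{hyp}(4), $G$ has a quasiconvex subgroup $Q*\Z$. The kernel of the natural map $Q*\Z\to\Z/m$ has $m$ free factors isomorphic to $Q$, so its second Betti number is at least $m$. This kernel is quasiconvex, and hence a virtual retract. Thus $\vb_2^k(G)\ge m$ for every $m$.
\end{proof}

A group is \emph{$2$-free} if its two-generator subgroups are free. By the work of Louder and Wilton \cite{LW} and of Linton \cite{Lin}, $2$-free one-relator groups are hyperbolic and virtually compact special.

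\begin{proof}[Proof of Corollary~\ref{C}]
The two-generator case is proved in \cite{GKL}. If $G$ has a one-relator presentation with at least three generators, then it is $2$-free by \cite[Theorem D]{JM}. Hence it is torsion-free and virtually compact special. Torsion-free one-relator groups have $b_2^{\F_2}\le1$, by Lyndon's asphericity theorem. So $\vb_2^{\F_2}(G)\le1$, and Theorem~\ref{A} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
Let $G$ be virtually compact special. It embeds in $\wh S$, which has finite cohomological dimension, so $G$ is torsion-free. Since $G$, $S$ and their finite-index subgroups are good, we have $\vb_2^{\F_2}(G)=\vb_2^{\F_2}(S)\le1$. By Theorem~\ref{A}, $G$ is free or a surface group. Such groups are distinguished by $b_2^{\F_2}$ and their abelianisations, so $G\cong S$.

Now let $G$ be a residually finite one-relator group, and let $S$ be free. By \cite[Theorem 1.1]{Jai}, $G$ is residually-$p$ for every $p$, and so is parafree. Parafree groups are $2$-free \cite{Bau}. Hence $G$ is virtually compact special, and the first case applies.
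\end{proof}

\section{On the profinite rigidity of direct products}

\subsection{Subdirect products and $L^2$-cohomology}

We first prove an $L^2$ analogue of the Baumslag--Roseblade theorem \cite{BR}, and of the virtual surjection to pairs established for limit groups in \cite{BHMS}.

\begin{thm}\label{vsp}
Let $G$ be finitely presented, and let $p_i\colon G\to G_i$, for $i=1,2$, be epimorphisms with $\bt(G_i)>0$. Suppose that $M_1\le\ker p_2$ and $M_2\le\ker p_1$ are commuting normal subgroups of $G$, and that each $p_i(M_i)$ is infinite. Then $\Lambda=(p_1,p_2)(G)$ has finite index in $G_1\times G_2$.
\end{thm}

Let $\Gamma$ be a finitely generated group, acting on $\ell^2\Gamma$ by $(\rho(g)w)(x)=w(xg)$. Evaluation on a finite generating set makes $Z^1(\Gamma;\ell^2\Gamma)$ a Hilbert space. Let $\HH(\Gamma)$ be the orthogonal complement of the coboundaries. Under left translation, it is a Hilbert $\Gamma$-module of dimension $\bt(\Gamma)$.

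For $N\le\Gamma$, an \emph{$N$-cycle} is a finitely supported family $z=(z_a)_{a\in N}$ in $\ell^2N\subseteq\ell^2\Gamma$ with $\sum_a(\rho(a)^{-1}-1)z_a=0$. It defines a bounded functional $f_z(c)=\sum_a\langle c(a),z_a\rangle$ on $\HH(\Gamma)$. The next lemma is a variant of the restriction argument of Peterson and Thom \cite{PeT}.

\begin{lem}\label{sep}
If $N\unlhd\Gamma$ is non-amenable, then the functionals $f_z$ given by $N$-cycles separate the points of $\HH(\Gamma)$.
\end{lem}

\begin{proof}
By non-amenability, there are a finite set $F\subseteq N$ and a constant $\kappa$ with
\begin{equation}\label{gap}
\|w\|^2\le\kappa\sum_{a\in F}\|\rho(a)w-w\|^2\qquad\text{for all }w\in\ell^2N.
\end{equation}
So, for every finite $F'$ with $F\subseteq F'\subseteq N$, the map $w\mapsto(\rho(a)w-w)_{a\in F'}$ is injective with closed range. The orthogonal complement of this range consists of $N$-cycles. Hence, if all the $f_z$ vanish at $c$, there is a single $w\in\ell^2N$ with $c(a)|_N=\rho(a)w-w$ for all $a\in N$.

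The function $h(x)=c(x)(1)$ satisfies $c(g)(x)=h(xg)-h(x)$. Thus $h-w$ is constant on $N$. Subtracting this constant, we may assume that $h$ is square-summable on $N$. Since $c(g)\in\ell^2\Gamma$, it is then square-summable on every coset $Ng=gN$. Applying \eqref{gap} on each coset and summing gives $\|h\|^2\le\kappa\sum_{a\in F}\|c(a)\|^2<\infty$. So $c$ is a coboundary, and therefore $c=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{vsp}]
Let $\HH=\HH(G_1)\otimes\HH(G_2)$ be the Hilbert tensor product. Its dimension over $G_1\times G_2$ is $\beta=\bt(G_1)\bt(G_2)>0$. Its dimension over $\Lambda$ is $[G_1\times G_2:\Lambda]\,\beta$, which is infinite if the index is. So it suffices to find a bounded, $\Lambda$-equivariant injection $\HH\to(\ell^2\Lambda)^m$ with $m$ finite.

Let $G$ act on $\ell^2\Lambda$ through $\rho$. For $\xi=c_1\otimes c_2$, define
\[
\omega_\xi(g,g')=\big(c_1(p_1g)\otimes\rho(p_2g)\,c_2(p_2g')\big)\big|_\Lambda .
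\]
This is a cup product followed by the $G$-equivariant restriction $\ell^2(G_1\times G_2)\to\ell^2\Lambda$, so it lies in $Z^2(G;\ell^2\Lambda)$. For fixed $g$ and $g'$, the assignment $\xi\mapsto\omega_\xi(g,g')$ extends to a bounded operator on $\HH$ that commutes with left translation by $\Lambda$. By continuity, $\omega_\xi$ is a cocycle for every $\xi\in\HH$.

Since $G$ is finitely presented, $\Z$ has a free $\Z G$-resolution whose term in degree two has finite rank $m$. Pull $\omega_\xi$ back along a chain homotopy equivalence from this resolution to the bar resolution. This gives a bounded $\Lambda$-equivariant map $\Phi\colon\HH\to(\ell^2\Lambda)^m$. We show that it is injective.

If $\Phi(\xi)=0$, then $\omega_\xi=\delta\eta$ for some $\eta\colon G\to\ell^2\Lambda$. For $a\in M_1$ and $b\in M_2$ we have $ab=ba$. We also have $\omega_\xi(b,a)=0$, because $p_1b=1$. Hence
\begin{equation}\label{torus}
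\omega_\xi(a,b)=(a-1)\eta(b)-(b-1)\eta(a).
\end{equation}
Put $N_i=p_i(M_i)$, so that $N_1\times N_2\le\Lambda$. Let $z$ be an $N_1$-cycle and $z'$ an $N_2$-cycle, and lift their indices to $M_1$ and $M_2$. Pair \eqref{torus} with $z_a\otimes z'_b\in\ell^2\Lambda$, and sum over $a$ and $b$. The right-hand side gives zero, since $z$ and $z'$ are cycles. The left-hand side gives $(f_z\otimes f_{z'})(\xi)$, as one checks on elementary tensors.

By Theorem~\ref{l2}(3), each $N_i$ is non-amenable. By Lemma~\ref{sep}, the $f_z$ and the $f_{z'}$ span dense subspaces of the duals of $\HH(G_1)$ and $\HH(G_2)$. So their tensor products separate the points of $\HH$, and $\xi=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{E}}

Put $P_i=\wh{\Gamma_i}$ and $Z=\wh\Z^d$, and identify $\wh G$ with $P_1\times\dots\times P_n\times Z$. Let $R_i$ be the product of all the factors other than $P_i$. Let $p_i\colon G\to P_i$ be the projection, $G_i$ its image and $K_i=G\cap R_i$ its kernel. The proof has three stages.
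\begin{itemize}
\item[(Step 1)] We compute the completion of $G_i$, by approximating one $L^2$-Betti number along two chains.
\item[(Step 2)] We use Theorem~\ref{vsp} to show that $G$ maps onto $G_1\times\dots\times G_n$.
\item[(Step 3)] We split off the kernel of this map.
\end{itemize}

\begin{claim}\label{c1}
The subgroup $K_i$ is dense in $R_i$. Consequently $\wh{G_i}=P_i$ and $\bt(G_i)>0$.
\end{claim}

\begin{proof}
Fix a prime $p$. For a finitely generated profinite group $U$, let $b(U)$ be the dimension of the space of continuous homomorphisms $U\to\Q_p$. This is additive on direct products, and $b(\wh H)=b_1(H)$ for finitely generated $H$. Choose a descending chain of open normal subgroups $U_m$ of $P_i$ with trivial intersection. By Theorem~\ref{l2}(1), $b(U_m)/[P_i:U_m]\to\bt(\Gamma_i)>0$. Also $[P_i:U_m]\to\infty$.

Let $W$ be any open normal subgroup of $R_i$ containing $K_i$. The subgroups $G^{(m)}=G\cap(U_m\times W)$ are normal in $G$, have intersection $K_i$, and satisfy
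\[
\frac{b_1(G^{(m)})}{[G:G^{(m)}]}=\frac{b(U_m)+b(W)}{[P_i:U_m][R_i:W]}\longrightarrow\frac{\bt(\Gamma_i)}{[R_i:W]} .
\]
By Theorem~\ref{l2}(1), this limit does not depend on $W$. Comparing with the choice $W=R_i$, we see that there is no other choice. As $\overline{K_i}$ is normal, it follows that $\overline{K_i}=R_i$. Hence $\wh{G_i}=\wh G/\overline{K_i}=P_i$, and Theorem~\ref{l2}(2) gives $\bt(G_i)\ge\bt(\Gamma_i)>0$.
\end{proof}

\begin{claim}\label{c2}
The map $G\to\Pi=G_1\times\dots\times G_n$ is surjective.
\end{claim}

\begin{proof}
We may assume that $n\ge2$. The normal subgroups $M_i=\bigcap_{j\ne i}K_j=G\cap(P_i\times Z)$ commute pairwise. As in \cite{BHMS}, we use the fact that $M_i$ contains the iterated commutator of the $n-1$ subgroups $K_j$ with $j\ne i$.

By Claim~\ref{c1}, each of the groups $p_i(K_j)$ is dense in $P_i$. So the closure of $p_i(M_i)$ contains the term $\gamma_{n-1}(\Gamma_i)$ of the lower central series. This term is infinite, because $\Gamma_i$ is non-amenable. Thus $p_i(M_i)$ is infinite.

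Theorem~\ref{vsp} now shows that, for $i\ne j$, the image of $G$ in $G_i\times G_j$ has finite index. Equivalently, $p_i(K_j)$ has finite index in $G_i$. It is also dense in $\wh{G_i}$, so $p_i(K_j)=G_i$. Taking iterated commutators again gives $p_i(M_i)\ge\gamma_{n-1}(G_i)$.

Hence the image of $G$ in $\Pi$ contains $\gamma_{n-1}(\Pi)$. Subgroups of finitely generated nilpotent groups are separable, so this image is closed in the profinite topology of $\Pi$. It is also dense in $\wh\Pi=P_1\times\dots\times P_n$, and so it equals $\Pi$.
\end{proof}

\begin{claim}\label{c3}
We have $G\cong\Pi\times\Z^d$.
\end{claim}

\begin{proof}
The kernel of $G\to\Pi$ is the central subgroup $T=G\cap Z$. Since $\wh G/\overline T=\wh\Pi$, we have $\overline T=Z$. The projection to the abelian group $Z$ is injective on $T$, so $T$ embeds in the finitely generated abelian group $G^{\mathrm{ab}}$. Therefore $\wh T$ embeds in the completion of $G^{\mathrm{ab}}$, and its image is the direct factor $Z$.

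It follows that $T\cong\Z^d$, and that $T/mT\to G^{\mathrm{ab}}/mG^{\mathrm{ab}}$ is injective for every $m$. So $T$ is a pure subgroup of $G^{\mathrm{ab}}$, and hence a direct summand. Thus $G$ retracts onto the central subgroup $T$.
\end{proof}

Claims~\ref{c1} and~\ref{c3} prove Theorem~\ref{E}.

\begin{proof}[Proof of Corollary~\ref{F}]
Write $G=G_1\times\dots\times G_n\times\Z^d$ as in Theorem~\ref{E}. Each $G_i$ is finitely presented and residually finite, which gives (1).

For (2), by Corollary~\ref{D} it suffices to show that $G_i$ is virtually compact special. Let $G_0\le A(\Delta)$ be a compact special subgroup of finite index in $G$. Put $H=G_0\cap G_i$, and let $K$ be the kernel of the projection $G_0\to G_i$. Write the centraliser of $K$ in $A(\Delta)$ as $\Z^m\times P$, as in Proposition~\ref{raag}(2). Then $Q=G_0\cap P$ is compact special. Elements of $K\cap P$ are central in $P$, so $K\cap P=1$, and $Q$ projects isomorphically onto a subgroup $\bar Q\le G_i$.

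Since $H$ centralises $K$, we have $[H,H]\le Q$. So $\bar Q\cap H$ is a finitely generated subgroup of $H$ that contains $[H,H]$, and in particular it is normal. It is infinite, because $\bt(H)>0$. By Theorem~\ref{l2}(3) it has finite index in $H$, and so $\bar Q$ has finite index in $G_i$.
\end{proof}

\section{Further questions}\label{questions}

The proof of Proposition~\ref{key} uses that a finite-dimensional representation over $\F_p$ has finite image. This fails over $\Q$, and the following case of a question from \cite{FM} remains open.

\begin{qu}
Let $G$ be a one-ended, torsion-free, cubulated hyperbolic group that is not a surface group. Is $\vb_2^{\Q}(G)$ infinite?
\end{qu}

A positive answer would follow from the existence of quasiconvex surface subgroups in such groups. Lemma~\ref{fp} relies on the theory of ends, and we know no substitute for it in higher degrees.

\begin{qu}
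Let $G$ be a hyperbolic compact special group of cohomological dimension $n\ge3$ over $\F_p$. Is $\vb_n^{\F_p}(G)$ positive?
\end{qu}

\end{document}
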